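\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Que}{Question}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\ii{\mathrm i}
\def\tO{\widetilde O}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Id}{Id}

\title[Energy cascade for smooth Euler flows]{Finite time energy cascade and dissipative limits for smooth solutions of the incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
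We prove that classical solutions of the unforced Euler equations on $\T^3$ can carry a definite amount of kinetic energy to infinitely small scales in finite time. Given any positive, nonincreasing, absolutely continuous function $e$, we construct global smooth solutions whose initial data converge strongly in $L^2$, and which converge weakly to a weak solution with kinetic energy $e$. Thus exact smooth solutions can generate oscillations from compact data, and dissipative weak solutions can be limits of conservative classical ones. Among the data independent of one coordinate, those for which compactness is lost form a dense meager set. The proof uses neither convex integration, nor a force, nor viscosity. The cascade is driven by a hierarchy of fast vortex dipoles of arbitrarily small total energy.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} incompressible Euler equations, energy cascade, loss of compactness, vortex dipoles, Baire category.

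\medskip\noindent{\sc MSC (2020): 35Q31 - 76B03 - 76B47 - 76F25.}

\section{Introduction}

We study the unforced incompressible Euler equations on $\T^3=\R^3/\Z^3$,
\begin{equation}\label{E}
\partial_t u+\diver(u\otimes u)+\nabla p=0,\qquad \diver u=0 .
\end{equation}
By a weak solution we mean a field $u\in C([0,T];L^2)$ which satisfies \eqref{E} in the sense of distributions for some pressure $p$. Its kinetic energy is
\[
e_u(t)=\int_{\T^3}|u|^2(x,t)\,dx ,
\]
and it is constant when $u$ is smooth.

Onsager \cite{On} explained turbulent dissipation by an inviscid cascade: the nonlinearity passes the energy to higher and higher wave numbers, and the infinitely many steps take a finite total time. He predicted that solutions with H\"older exponent below $1/3$ may lose energy. This threshold is now known to be correct, by \cite{CET} on one side and by the convex integration schemes of \cite{DS,Is,BDSV} on the other.

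Convex integration, however, inserts the small scales by hand, and its approximations solve \eqref{E} only up to a Reynolds stress. The results of De Rosa and Tione \cite{DT} show how far its output is from classical dynamics. In a suitable complete space of H\"older solutions the typical energy profile is monotone on no interval, and smooth solutions are nowhere dense among the H\"older ones. This leaves open whether the cascade itself can be performed by classical solutions.

\begin{Que}
Let $u^N$ be smooth solutions of \eqref{E} on $[0,T]$ whose initial data converge strongly in $L^2$. Can they lose compactness in $L^2$ at a later time? Can their limit be a weak solution which dissipates energy?
\end{Que}

The strong convergence of the data is the point of the question. DiPerna and Majda \cite{DM} gave sequences of smooth solutions in which oscillations persist or develop, see also \cite{BT}, but there the data already oscillate. On the other hand, the answer is negative as long as the limit datum generates a Lipschitz solution \cite{Li,BDS}. We answer both questions affirmatively, and we prescribe the rate of the cascade.

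\begin{theorem}\label{t_main}
Let $e:[0,T]\to(0,\infty)$ be absolutely continuous and nonincreasing. There exist solutions $u^N\in C^\infty(\T^3\times\R)$ of \eqref{E} and a weak solution $u$ on $[0,T]$ such that
\[
u^N(0)\to u(0)\ \text{ strongly in }L^2,\qquad u^N(t)\rightharpoonup u(t)\ \text{ weakly in } L^2\ \text{ and }\ e_u(t)=e(t)\quad\forall t\in[0,T].
\]
\end{theorem}

Let $\Pi_M$ be the projection on the wave numbers of size at most $M$. Since each $u^N$ conserves energy, the theorem gives
\[
\lim_{M\to\infty}\lim_{N\to\infty}\|(\Id-\Pi_M)u^N(t)\|_{L^2}^2=e(0)-e(t).
\]
So no energy lies at infinitely small scales initially, and the amount $e(0)-e(t)$ has arrived there by time $t$. A little Sobolev regularity of the data does not prevent this.

\begin{corollary}\label{c_sob}
There is $s_0>0$ with the following property. For all $\eps,T>0$ there are global smooth solutions $u^N$ of \eqref{E} with $e_{u^N}\ge1$ and $\sup_N\|u^N(0)\|_{H^{s_0}}<\infty$, such that
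\[
\limsup_{N\to\infty}\|\Pi_Mu^N(T)\|^2_{L^2}\le\eps\qquad\text{for every }M .
\]
\end{corollary}

It is natural to ask, in the spirit of \cite{DT}, how typical this behaviour is. Let $\mathcal H$ be the space of divergence free fields in $L^2(\T^3;\R^3)$ which do not depend on $x_3$. Smooth data in $\mathcal H$ generate global smooth solutions. We call $u_0\in\mathcal H$ \emph{cascading} if there are $T>0$ and smooth solutions $u^N$ on $[0,T]$ such that $u^N(0)\to u_0$ in $L^2$, while no subsequence of $u^N(T)$ converges strongly in $L^2$.

\begin{theorem}\label{t_baire}
The set of cascading data is dense and meager in $\mathcal H$.
\end{theorem}

The new part is the density. Meagerness follows from a standard argument, see \cite{Li,Ga,Lin}.

To our knowledge these are the first examples of loss of $L^2$ compactness for smooth solutions of \eqref{E} with precompact data. The singularities constructed in \cite{El,ABC} concern the growth of derivatives, which need not move any energy. The measure-valued solutions of \cite{SW} are generated by weak solutions, not by classical ones.

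The closest constructions are those of Bru\`e and De Lellis \cite{BD} and the subsequent ones, such as \cite{Ch,CP}. As in these works and in \cite{DM}, our solutions have the form $u=(v,\theta)$, where the third component $\theta$ is a scalar mixed by a planar field $v$. In \cite{BD,Ch,CP} the field $v$ is chosen freely and is sustained by an external force. Fields which mix in finite time go back to \cite{Ai,De}, and their effect on diffusing scalars is studied in \cite{DEIJ,EL,AV}. In \cite{BSW} the mixing field is a weak Euler solution obtained by convex integration. Our difficulty is that the mixing must be done by exact smooth solutions of the planar Euler equations, so that all of it has to be encoded in initial data which are compact in $L^2$.

We use vortex dipoles. A dipole with circulations $\pm\Gamma$ and size $r$ has speed of order $\Gamma/r$, but its energy is only $\Gamma^2$ times a logarithm. We launch it almost vertically. It then winds around the torus very fast, inside a thin vertical lane which drifts slowly through the fluid. It leaves behind a vertical displacement, the drift of Darwin \cite{Da}. A group of $n$ dipoles produces in this way a shear of strength $n\Gamma$ at an energy cost of about $n\Gamma^2$. The former can be large while the latter is small. We place infinitely many groups one behind the other, accumulating on a moving line. Between two groups a smooth background flow tilts the material directions, so that the shears compose hyperbolically. A scalar which has crossed all the groups oscillates at infinitely small scales.

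Some ingredients have precedents. Stirring by Darwin drift is studied in \cite{TC}, dipoles are the building blocks of the convex integration scheme in \cite{BCK}, and the composition of strong shears is used in \cite{DEIJ,EL}. To keep the vortex cores concentrated we combine the energy method of \cite{Tu} with the iteration of \cite{MP}. Confinement for polynomially long times was proved by related means in \cite{Me}. We prove the version that we need.

\section{Notations and main Proposition}

\subsection{Notation}
Points and vectors of the plane are identified with complex numbers, $z=x+\ii y$ and $v=v_1+\ii v_2$. A dot is the Euclidean product, a bar is complex conjugation, and $\nabla^\perp=\ii\nabla$. On $\T^2$, $|z|$ is the distance from the origin. We let $G$ be the Green function with $\Delta G=\delta_0-1$, and we set
\[
K=\nabla^\perp G,\qquad K_0(z)=\frac{\ii}{2\pi\bar z},\qquad \mathsf S(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix}.
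\]
Near the origin $K-K_0$ is smooth and odd. We write $\|\cdot\|$ for the norm of $L^2(\T^2)$, and for the operator norm of a matrix.

If $v$ solves the Euler equations on $\T^2$ and $\partial_t\theta+v\cdot\nabla\theta=0$, then $u=(v,\theta)$ solves \eqref{E}. For smooth data both $v$ and $\theta$ are global and smooth. For $\gamma>0$ and a positive integer $m$, this system is invariant under
\begin{equation}\label{scaling}
(v,\theta)\mapsto\Big(\frac\gamma m\,v(mz,\gamma t),\ \theta(mz,\gamma t)\Big).
\end{equation}

\subsection{Main proposition}
A smooth divergence free field $v_*$ on $\T^2$ is called a \emph{background} if $\curl v_*=0$ in a strip $\{|x|\le4\delta\}$, the function $\partial_yv_{*,1}(0,\cdot)$ does not vanish identically, and
\begin{equation}\label{small}
\Big|\int_{\T^2} v_*\Big|+\|K\|_{L^1}\|\curl v_*\|_{L^\infty}\le\frac1{100}.
\end{equation}

\begin{prop}\label{p_main}
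There is $s_0>0$ such that the following holds. Given a background $v_*$ and $\eps>0$, there exist $T_0>0$ and smooth solutions $v^N$ of the Euler equations on $\T^2$, with flows $\Phi^N_{s,t}$ from time $s$ to time $t$, with these properties.
\begin{itemize}
\item[(i)] $v^N\to v$ in $C([0,T_0];L^2)$, $\|v(0)-v_*\|\le\eps$, and $v^N(0)$ is bounded in $H^{s_0}$.
\item[(ii)] For $0\le s\le t\le T_0$, the maps $\Phi^N_{s,t}$ converge in measure to a measure preserving map $Y_{s,t}$.
\end{itemize}
Moreover, let $P_{s,t}$ be the adjoint of the isometry $\varphi\mapsto\varphi\circ Y_{s,t}$ of $L^2$. There are constants $C,c>0$ and a sequence $g_k\downarrow0$ such that:
\begin{itemize}
\item[(iii)] if $|f|\le1$, then $t\mapsto\|P_{0,t}f\|^2$ is $C$-Lipschitz on $[0,T_0)$;
\item[(iv)] for every $t_*\in[0,T_0)$ and all large $k$ there is $f$ with $|f|\le1$ and $\|f\|^2-\|P_{t_*,t_*+g_k}f\|^2\ge cg_k$.
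\end{itemize}
\end{prop}

By (ii), composition with $\Phi^N_{s,t}$ converges strongly to composition with $Y_{s,t}$. Therefore
\begin{equation}\label{weak}
f\circ(\Phi^N_{s,t})^{-1}\rightharpoonup P_{s,t}f\quad\text{for all } f\in L^2,\qquad\quad P_{0,t}=P_{s,t}P_{0,s}.
\end{equation}

\section{Proof of the main Theorems}

We first show that Proposition \ref{p_main} allows us to prescribe the loss of variance of the scalar.

\begin{lemma}\label{l_spectral}
Let $T_1<T_0$ and $0\le h\in L^1(0,T_1)$. There is $\theta_0\in L^2$ with zero mean such that $\|P_{0,t}\theta_0\|^2=\int_t^{T_1}h$ for all $t\in[0,T_1]$.
\end{lemma}

\begin{proof}
The operator $Q_t=P_{0,t}^*P_{0,t}$ is the orthogonal projection on the range of $P_{0,t}^*$, and $\|Q_tf\|=\|P_{0,t}f\|$. By \eqref{weak} these ranges decrease with $t$. By (iii) and density, $Q_t$ is strongly continuous. Hence there is a projection valued measure $E$ on $(0,T_1]$ with $E((s,t])=Q_s-Q_t$. If $|f|\le1$, then by (iii) the measure $\|E(\cdot)f\|^2$ has a density $h_f\le C$.

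Let $A\subset(0,T_1)$ have positive measure and let $t_*$ be a density point of $A$. Take $f$ from (iv) and put $\tilde f=f\circ Y_{0,t_*}$, so that $P_{0,t_*}\tilde f=f$. Then $\int_{t_*}^{t_*+g_k}h_{\tilde f}\ge cg_k$, whereas the complement of $A$ contributes only $o(g_k)$ to this integral. So $\int_Ah_{\tilde f}>0$ for large $k$.

By exhaustion, there are disjoint sets $A_j$ covering almost all of $(0,T_1)$, and functions $|f_j|\le1$ with $h_{f_j}>0$ on $A_j$. The orthogonal sum
\[
\theta_0=\sum_j\Big(\int_{A_j}\sqrt{h/h_{f_j}}\,dE\Big)f_j
\]
satisfies $\|Q_t\theta_0\|^2=\int_t^{T_1}h$. It has zero mean, because $Q_{T_1}\theta_0=0$ and $Q_{T_1}1=1$.
\end{proof}

\subsection{Proof of Theorem \ref{t_main}}
Fix any background, for instance a small multiple of $\nabla^\perp(\chi(x)\cosh(2\pi x)\cos(2\pi y))$, where $\chi$ is a cut-off equal to $1$ near $0$. Apply Proposition \ref{p_main}. Set $T_1=T_0/2$ and $\gamma=T_1/T$, and choose $m$ so large that $e_0:=\gamma^2m^{-2}\|v(0)\|^2\le e(T)$. Let $\theta_0$ be given by Lemma \ref{l_spectral} for $h(t)=-\gamma^{-1}e'(t/\gamma)$.

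Take smooth functions $\theta^N_0$ converging in $L^2$ to $\theta_0+\sqrt{e(T)-e_0}$, and let $\theta^N$ be their transport by $v^N$. Transport is an isometry of $L^2$, so \eqref{weak} gives
\[
\theta^N(t)\rightharpoonup\theta(t):=P_{0,t}\theta_0+\sqrt{e(T)-e_0},\qquad \|\theta(t)\|^2=e(t/\gamma)-e_0 .
\]
Since $v^N$ converges strongly, $\|v(t)\|$ is constant and $(v,\theta)$ solves \eqref{E} in the sense of distributions. It is weakly continuous in time and has continuous norm, so it belongs to $C([0,T_1];L^2)$. The rescaling \eqref{scaling} concludes the proof. \qed

\subsection{Proof of Corollary \ref{c_sob}}
Assume $\eps<1$, and repeat the previous proof with $e(0)=4$ and $e(T)=\eps/4$. This time take $\theta_0^N$ equal to one fixed smooth function, at distance at most $\sqrt\eps/2$ from $\theta(0)$. The data are bounded in $H^{s_0}$ by (i), and have energy at least $1$ for large $N$. The weak limit at time $T$ has norm at most $\sqrt\eps$. \qed

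\subsection{Proof of Theorem \ref{t_baire}}
Fields of the form $a+\nabla^\perp\psi$, where $a$ is constant and $\psi$ is a trigonometric polynomial with $\psi(0,\cdot)$ nonconstant, are dense among the planar divergence free fields. Let $\psi_h$ be a harmonic function on $\R\times\T$ which equals $\psi$ on $\{x=0\}$. As $\delta\to0$, the function $\psi+\chi(x/\delta)(\psi_h-\psi)$ converges to $\psi$ in $H^1$, because $\psi_h-\psi=O(|x|)$. Thus multiples of backgrounds are dense.

By (i) and \eqref{scaling} with $m=1$, the fields $v(0)$ of Proposition \ref{p_main} and their multiples are dense as well. For each of them, Lemma \ref{l_spectral} shows that $\{f:\|P_{0,T_1}f\|=\|f\|\}$, which is the range of $Q_{T_1}$, is a proper closed subspace of $L^2$. For every $f$ in its dense complement, the datum $(v(0),f)$ and its rescalings are cascading.

We turn to meagerness. Let $\phi\in\mathcal H$ be smooth and let $u_\phi$ be the solution that it generates. By the energy estimate, for each $m$ there is $\eta(\phi,m)>0$ such that every smooth solution with datum in the open ball of radius $\eta(\phi,m)$ about $\phi$ stays within $1/m$ of $u_\phi$, as long as it exists and $t\le m$. Let $O_m\subset\mathcal H$ be the union of these balls, which is open and dense. If $u_0\in\bigcap_mO_m$ and $u^N(0)\to u_0$, then $u^N(T)$ is a Cauchy sequence. So $u_0$ is not cascading. \qed

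\section{Proof of Proposition \ref{p_main}}

\subsection{The initial data}
We fix first a large integer $b$, then a small $T_0$, and finally a large integer $\lambda_1$. The initial vorticity is organized in \emph{blocks} $k=1,2,\dots$. The parameters of block $k$ are $\lambda=\lambda_k$ and
\begin{gather*}
R=\lambda^b,\qquad n=R^b,\qquad w=n^{-b},\qquad V=w^{-b},\qquad \sigma=V^{-b},\qquad \lambda_{k+1}=\sigma^{-b},\\
g=\lambda^{-1},\qquad \Gamma=\frac{\lambda^8}{n},\qquad r=\frac{\Gamma}{4\pi V},\qquad J=b^{20}.
\end{gather*}
We add the index $k$ when needed, and we put $\sigma_0=\lambda_1^{-1/b}$.

A letter $C$ \emph{in an exponent} is an absolute constant, and $b$ is large compared with all of these. All other constants depend only on $v_*$ and $b$. In particular they do not depend on $N$, $k$ or $\lambda_1$, so that they, and the logarithms of the parameters of block $k$, are at most $\lambda^{1/100}$. We write $\tO(A)$ for a quantity bounded by $w^{-C}A$. Note that $\tO(1/V)\le V^{-9/10}$.

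Block $k$ consists of $J$ \emph{stages} of $n$ dipoles each. Dipole $j$ is made of two probability densities $\rho_j^\pm$ and has vorticity $\Gamma(\rho_j^+-\rho_j^-)$. If $X_j^\pm$ are the centers of mass, we set
\[
z_j=x_j+\ii y_j=\frac{X^+_j+X_j^-}2,\qquad d_j=X_j^+-X_j^-,\qquad q_j=\frac{\Gamma}{2\pi\ii\,\overline{d_j}} .
\]
Thus $q_j$ is the self-induced velocity of a pair of point vortices. The dipoles of stage $m\in\{1,\dots,J\}$ are labelled by $j=(m-1)n+l$ with $1\le l\le n$, and we choose
\[
z_j(0)=-(J+1-m)g+\frac{lw}n,\qquad q_j(0)=\ii V_j-1,\qquad\text{where } V_j=V\Big(1+\frac j{n^3}\Big).
\]
We also put $r_j=\Gamma/(4\pi V_j)$. So the stages have width $w$, they are separated by gaps of size about $g$, and the blocks accumulate at $x=0$ from the left.

Initially $\rho_j^\pm$ is smooth, radial, bounded by $1/(\pi\sigma^2)$ and supported in a disc of radius $2\sigma$, and its energy defect, defined in Lemma \ref{l_riesz}, is at most $\sigma^2$. A slight mollification of the uniform density on a disc of radius $\sigma$ has these properties.

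Let $v^N$ be the solution which has the same mean as $v_*$, and whose initial vorticity is $\curl v_*$ plus the vorticity of the blocks $1,\dots,N$. Each piece of vorticity is transported by $v^N$. We decompose accordingly
\[
v^N=v^{[0]}+\sum_{k=1}^Nv^{[k]},\qquad v^{[k]}=\sum_{j}v_j,\qquad v_j=\Gamma K*(\rho_j^+-\rho_j^-),
\]
where $v^{[0]}$ consists of the mean and of the velocity induced by the transport of $\curl v_*$. All these objects depend on $N$. By \eqref{small}, $|v^{[0]}|\le1/100$.

\subsection{The two main estimates}
The first estimate says that the dipoles survive and keep to their lanes. It is proved in Section \ref{s_motion}.

\begin{prop}\label{p_motion}
The following holds on $[0,T_0]$, for every $N$.
\begin{itemize}
\item[(a)] $\curl v^{[0]}=0$ in $\{|x|\le3\delta\}$, and $\rho_j^\pm$ is supported in the disc $B(X_j^\pm,\sigma^{1/4})$.
\item[(b)] $|q_j-\ii V_j|\le\lambda$ and $|\dot z_j-\ii V_j|\le2\lambda$.
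\item[(c)] $|\dot x_j+1|\le1/20$ and $|\dot x_j(t)-\dot x_j(s)|\lesssim|t-s|+V^{-1/3}$.
\item[(d)] For any two distinct dipoles $j,l$, in any blocks,
\[
\frac12\le\frac{x_j(t)-x_l(t)}{x_j(0)-x_l(0)}\le2,\qquad|\dot x_j-\dot x_l|\lesssim|x_j(0)-x_l(0)| .
\]
\end{itemize}
\end{prop}

By (a) and the first bound in (b), we have $d_j=-2r_j(1+O(\lambda/V))$ and
\begin{equation}\label{far}
|\nabla^mv_j(z)|\lesssim\frac{\Gamma r}{|z-z_j|^{m+2}}\qquad\text{if }|z-z_j|\ge4r,\quad 0\le m\le4 .
\end{equation}
In particular:
\begin{equation}\label{farblock}
\text{the dipoles of a block at distance $\ge w^2$ from a point contribute $\tO(1/V)$ there, in $C^4$.}
\end{equation}

We call a point with $|x|\le2\delta$ \emph{quiet} at time $t$ if, for each $k$, its horizontal distance from all dipoles of block $k$ is at least $w_k^2$. At quiet points $v^N-v^{[0]}$ is smaller than $1/\lambda_1$ in $C^4$. So $|v^N|\le1/50$ there, the derivatives of $v^N$ up to order four are bounded, and the fluid moves to the right, relative to any dipole, with speed in $[0.9,1.1]$.

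In $\{|x|\le2\delta\}$ the field $v^{[0]}$ and its spatial derivatives are Lipschitz in time, because its vorticity stays away from this strip and moves with bounded speed. Since $v^{[0]}(0)=v_*$, for small $T_0$ there are an interval $I_0$ and $c_0\in(0,1)$ such that
\begin{equation}\label{twist}
|\partial_yv^N_1|\ge c_0\qquad\text{at the quiet points of }\{|x|\le3T_0\}\times I_0 .
\end{equation}

The second estimate says that a stage acts as a strong vertical shear. It is proved in Section \ref{s_stage}.

\begin{prop}\label{p_stage}
Let $x_S$ be the abscissa of the first dipole of a stage $S$, and let $[t_*,t_*+7w]\subset[0,T_0]$. Consider the trajectories of $v^N$ which at time $t_*$ are in the \emph{entrance strip} $\{w\le x_S(t_*)-x\le3w\}$. Apart from a set of starting points of measure $O(w\lambda^{-2})$, they satisfy the following on the \emph{window} $[t_*,t_*+7w]$.
\begin{itemize}
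\item[(a)] They move by at most $w/2$, and they stay at distance at least $r/2$ from the points $X_j^\pm$. In particular they end at least $w$ to the right of the stage.
\item[(b)] $\nabla\Phi^N_{t_*,t_*+7w}=\mathsf S(\Sigma)+O(\lambda^{-10})$ for some $|\Sigma|\ge\lambda^2$. The Jacobian between any two times of the window has norm at most $\lambda^C$.
\end{itemize}
\end{prop}

\subsection{Proof of (i), (ii) and (iii)}
We have $\|v_j\|^2\lesssim\Gamma^2\log(1/\sigma)$. For distinct dipoles of one block, an integration by parts and \eqref{farblock} give $\int v_j\cdot v_l=\tO(V^{-2})$. Since $n\Gamma^2=\lambda^{16}/n$, we obtain at all times
\begin{equation}\label{energy}
\|v^{[k]}\|\le\lambda_k^{-1},\qquad \|v^{[k]}\|_{H^1}\le\lambda_{k+1}=\lambda_k^{b^6}.
\end{equation}
By interpolation $v^N$ is bounded in $L^\infty(0,T_0;H^{s_0})$ with $s_0=b^{-7}$. By the equation it is precompact in $C([0,T_0];L^2)$. Passing to a subsequence and taking $\lambda_1$ large, we get (i).

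We may also assume that the abscissa of the last dipole of block $N$ converges uniformly to a Lipschitz function $x_\infty(t)$, the \emph{front}, with $|\dot x_\infty+1|\le1/20$. Fix $k$ and let $N$ be large. By Proposition \ref{p_motion}(d), the blocks $k'>k$ lie within $g_k/20$ of the front, and the blocks $k'\le k$ lie at least $g_k/3$ to its left. So the two strips
\begin{equation}\label{strips}
\{0.1\,g_k\le|x-x_\infty(t)|\le0.3\,g_k\}
\end{equation}
are quiet. In $\{|x-x_\infty|\ge0.1g_k\}$ the fields $v^N$ have uniformly bounded vorticity, are uniformly log-Lipschitz, and converge uniformly to $v$.

To prove (ii), let $\mathcal B(t)=\{|x-x_\infty(t)|<g_k/4\}$ and take a starting point outside $\overline{\mathcal B(s)}$. Its trajectories under $v^N$ converge to its trajectory under $v$ until the first time $t_1$ at which the latter reaches $\overline{\mathcal B}$. This can only happen on the left side of $\mathcal B$.

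By \eqref{energy} and incompressibility, outside a set of starting points of measure $O(1/(g_k\lambda_{k+1}))$, the time integral of $|\sum_{k'>k}v^{[k']}|$ along the trajectory of $v^N$ is at most $g_k/100$. The rest of the velocity is bounded by $1/50$ to the right of block $k$. Such a trajectory therefore moves by at most $g_k$ during $[t_1,t_1+g_k]$, and afterwards it stays to the right of $\mathcal B$, in the quiet region. There the fields $v^N$ converge uniformly and have a Lipschitz constant independent of $k$. Hence
\[
\limsup_{N,N'\to\infty}\big|\{|\Phi^N_{s,t}-\Phi^{N'}_{s,t}|>Cg_k\}\big|\lesssim g_k+\frac1{g_k\lambda_{k+1}} .
\]
Letting $k\to\infty$ proves (ii).

For (iii), note that by \eqref{weak} the function $\theta(t)=P_{0,t}f$ is a weakly continuous solution of the transport equation with field $v$, that $|\theta|\le1$, and that $\|\theta(t)\|$ is nonincreasing. Away from the front, $v$ is locally in $L^\infty_tW^{1,2}_x$. By the commutator lemma of DiPerna and Lions \cite{DL}, $\theta^2$ solves the same equation there.

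Let $\chi_k$ be a function of $(x-x_\infty(t))/g_k$ which passes from $0$ near the front to $1$ away from it, across the strips \eqref{strips}. Since $|v|\le1/50$ in these strips, $|\frac d{dt}\int\chi_k\theta^2|\le C$ uniformly in $k$. So $\|\theta(t)\|^2$ agrees almost everywhere with a $C$-Lipschitz function. By monotonicity it agrees with it on $(0,T_0)$, and by weak lower semicontinuity also at $t=0$.

\subsection{Proof of (iv)}
Let $k$ be large, let $I_1$ be the middle third of $I_0$, and set
\[
\mathcal R=\Big\{\frac{g_k}8\le x_\infty(t_*)-x\le\frac{g_k}4\Big\}\times I_1,\qquad f=\mathbf 1_{\mathcal R}\cos(2\pi\Lambda y).
\]
The integer $\Lambda$ will be large, depending on $k$ but not on $N$. We follow the trajectories of $v^N$ which start in $\mathcal R$ at time $t_*$, for large $N$.

\smallskip\emph{Step 1: good trajectories.} A trajectory which approaches a stage of block $k'$ from the left is in its entrance strip at one of the times $t_*+lw_{k'}$, $l=0,1,\dots$. We call the trajectory \emph{good} if, for every stage of the blocks $k+1,\dots,N$, it is outside the exceptional set of Proposition \ref{p_stage} at the first such time. There are $O(g_k/w_{k'})$ such times up to $t_*+g_k$. Since the flow preserves area, the other trajectories have measure
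\[
O\Big(g_k\sum_{k'>k}\lambda_{k'}^{-2}\Big)\le\frac{|\mathcal R|}{200}.
\]
A good trajectory crosses all these $M=J(N-k)$ stages before time $t_*+g_k$. It stays in $\{|x|\le3T_0\}\times I_0$, and it is at quiet points outside the windows.

\smallskip\emph{Step 2: stretching.} Fix a good trajectory. Let $t_1<\dots<t_M$ be the initial times of its windows, and put $t_0=t_*$ and $t_{M+1}=t_*+g_k$. Let $A_m$ be the Jacobian from $t_m$ to $t_{m+1}$, and set
\[
B_{m,l}=A_{l-1}\cdots A_m,\qquad\tau_m=B_{0,m}e_1 .
\]
A subscript $(m)$ refers to the block containing the $m$-th stage; for $m=0$ we use block $k+1$, and for $m>M$ block $N$. Let $\mathcal C_m(a)=\{\xi:|\xi_1|\ge ag_{(m)}|\xi|\}$ and $c_1=c_0/10$. We claim that for $1\le m\le M$
\begin{equation}\label{cone}
\xi\in\mathcal C_m(c_1/2)\quad\Longrightarrow\quad|A_m\xi|\ge\lambda_{(m)}^{1/2}|\xi|,\quad\text{and } A_m\xi\in\mathcal C_{m+1}(c_1)\text{ if }m<M .
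\end{equation}

Indeed, by Proposition \ref{p_stage}(b) the image $\xi'$ of $\xi$ at the end of the window satisfies $|\xi_1'|\le2|\xi_1|$ and $|\xi_2'|\ge\lambda_{(m)}^2|\xi_1|/2\gtrsim\lambda_{(m)}|\xi|$. The Jacobian over the rest of $[t_m,t_{m+1}]$ is $\Id+O(g_k)$, which gives the expansion. If $m<M$, this remaining time lies between $g_{(m)}/4$ and $3g_{(m)}$. So the Jacobian is $\Id+\int\nabla v^Ndt+O(g_{(m)}^2)$, and by \eqref{twist} its upper right entry has modulus at least $c_0g_{(m)}/5$. As $|\xi_1'|\le4g_{(m)}^2|\xi_2'|$, the claim follows.

Since $A_0=\Id+O(g_k)$, we have $\tau_m\in\mathcal C_m(c_1)$ for $1\le m\le M$. For $1\le m<l$, the most contracted direction of the unimodular matrix $B_{m,l}$ lies outside $\mathcal C_m(c_1/2)$, by \eqref{cone}. It therefore makes an angle at least $cg_{(m)}$ with $\tau_m$, and
\begin{equation}\label{norm}
\|B_{m,l}^{-1}\|=\|B_{m,l}\|\lesssim\lambda_{(m)}\frac{|\tau_l|}{|\tau_m|}.
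\end{equation}
This extends to $m=0$.

\smallskip\emph{Step 3: linearization.} During $[t_m,t_{m+1}]$, the Jacobians along the trajectory are at most $\lambda_{(m)}^C$, and $|\nabla^2v^N|\le V_{(m+1)}^C$ within distance $r_{(m+1)}/4$ of it. By the variation of constants formula there is $L_m=V_{(m+1)}^C$ with the following property. If another trajectory differs from ours by $\zeta_m$ at time $t_m$, and $|\zeta_{m+1}|\le1/L_m$, then
\[
\zeta_m=A_m^{-1}\zeta_{m+1}+\mathcal E_m,\qquad|\mathcal E_m|\le L_m|\zeta_{m+1}|^2 .
\]
If the $l$-th stage lies in a block $k'\ge k+2$, then $|\tau_l|\ge\lambda_{k'-1}^{J/2}/2$ and $L_{l+1}\le\lambda_{k'-1}^{Cb^{16}}$. Since $J=b^{20}$,
\[
\sum_{l=0}^M\frac{L_{l+1}^3}{|\tau_l|}\le\Theta,
\]
where $\Theta$ depends on $k$, but not on $N$ or on the good trajectory.

Let $H\ge1$, put $\ell=H/(\Lambda|\tau_{M+1}|)$, and assume $|\zeta_{M+1}|\le\ell$. We show by downward induction that $|\zeta_m|\le2L_mH/(\Lambda|\tau_m|)$, provided $\Lambda\ge16H\Theta$. If this holds for all larger indices, then $|\zeta_{l+1}|\le1/L_l$ for $l\ge m$, and by \eqref{norm}
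\begin{equation}\label{lin}
|\zeta_m-B_{m,M+1}^{-1}\zeta_{M+1}|=\Big|\sum_{l=m}^MB_{m,l}^{-1}\mathcal E_l\Big|\le\frac{L_mH}{\Lambda|\tau_m|}\cdot\frac{16H\Theta}{\Lambda}.
\end{equation}
A further use of \eqref{norm} closes the induction.

\smallskip\emph{Step 4: conclusion.} Write $\Phi=\Phi^N_{t_*,t_*+g_k}$. Since $\Phi$ preserves area, the gradient of $y\circ\Phi^{-1}$ at the endpoint of the trajectory has length $|\tau_{M+1}|$. By \eqref{lin} with $m=0$, on the disc of radius $\ell$ about this endpoint, the phase $\Lambda\,y\circ\Phi^{-1}$ is within $16L_0H^2\Theta/\Lambda$ of an affine function whose gradient has length $H/\ell$.

We discard the trajectories starting within $2L_0H/\Lambda$ of $\partial\mathcal R$. For the others, the disc is contained in $\Phi(\mathcal R)$. Choose $H$ large and then $\Lambda$ large. Then the remaining good endpoints fill at least $99\%$ of $\Phi(\mathcal R)$. Each of them lies in a dyadic square contained in $\Phi(\mathcal R)$, with diameter between $\ell/2$ and $\ell$, on which the average of $f\circ\Phi^{-1}$ has modulus at most $1/10$.

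The maximal squares in this family are disjoint, and their diameters tend to zero uniformly as $N\to\infty$. For continuous $\varphi$, it follows from \eqref{weak} and the Cauchy--Schwarz inequality that
\[
\Big|\int\varphi\,P_{t_*,t_*+g_k}f\Big|\le\Big(\frac1{10}+\frac1{10}\Big)|\mathcal R|^{1/2}\|\varphi\| .
\]
Since $\|f\|^2\ge|\mathcal R|/3$ and $|\mathcal R|=g_k|I_1|/8$, this proves (iv). \qed

\section{Motion of the dipoles}\label{s_motion}

In this section we prove Proposition \ref{p_motion}. We fix $N$ and write $v=v^N$ and $\Phi_t=\Phi^N_{0,t}$. We argue by continuity in time. We work on an interval on which (a) and the first bound in (b) hold, $|x_j|\le\delta$, and the ratios in (d) lie in $[1/3,3]$, and we improve each of these assumptions. They suffice for \eqref{far} and \eqref{farblock}. Any two dipoles, one of which is in block $k$ and the other in a block $k'\le k$, are at horizontal distance much larger than $w_{k'}^2$.

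Fix a block $k$. We set $v^<=\sum_{k'<k}v^{[k']}$, $\omega^<=\curl v^<$ and $v^>=\sum_{k'>k}v^{[k']}$. Let $\Omega_k(t)$ be the set of points with $|x|\le2\delta$ whose horizontal distance from the dipoles of each block $k'<k$ is at least $w_{k'}^2$. It contains a vertical strip around all the dipoles of the blocks $k,\dots,N$. In $\Omega_k$ the function
\[
W=W_k:=\overline{v^<}
\]
is holomorphic, with $|W|\le1/50$ and $\|W\|_{C^4}\lesssim1$.

\begin{lemma}\label{l_low}
In $\Omega_k$ we have $|\partial_t\nabla^mW|\le\lambda^{1/2}$ for $m\le2$. Moreover $|\partial_tW(t,z)-\partial_tW(s,z)|\le\lambda V^{-1/2}$ if $|t-s|\le1/V$.
\end{lemma}

\begin{proof}
Let $Q$ denote quantities bounded by $\sigma_{k-1}^{-C}=\lambda^{C/b}$. We have
\[
\partial_tv^<(t,z)=-\int\nabla K(z-\Phi_t\xi)\,v(t,\Phi_t\xi)\,\omega^<(0,\xi)\,d\xi ,
\]
and the kernel is evaluated at distance at least $1/Q$ from its singularity. On the support of $\omega^<$ we have $v=v^<+O(V^{-9/10})$. Since $|\omega^<|\le Q$, the field $v^<$ is bounded, and $\frac12$-H\"older in space, with constant $Q$. It is also $\frac12$-H\"older in time with constant $Q$, because $\omega^<$ is carried with speed at most $Q$ by an area preserving flow. Both claims follow.
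\end{proof}

\subsection{The cores}

\begin{lemma}\label{l_core}
Each $\rho_j^\pm$ is supported in $B(X_j^\pm,\sigma^{1/4}/2)$.
\end{lemma}

\begin{proof}
Let $\rho$ be one of these densities, lifted to the plane, let $X$ be its center, and let $\gamma=\pm\Gamma$ be its circulation. In this proof $A$ denotes quantities bounded by $V^C=\sigma^{-C/b}$. In $B(X,2\sigma^{1/4})$ we write
\[
v=\gamma K_0*\rho+\nabla^\perp\psi+v^>,\qquad|v^>|\le\sigma^{10}.
\]
Here $\psi$ accounts for $v^<$, for the other vortices of block $k$, and for $\gamma(K-K_0)*\rho$. The derivatives of $\psi$ of orders one to three are bounded by $A$, and so is $\dot X$.

We also have $|\partial_t\nabla^2\psi|\le A$. For $v^<$ this is Lemma \ref{l_low}. For a vortex $\rho'$ of block $k$ and a function $\varphi$ which is smooth near its support, the self-induced part of $\frac d{dt}\int\varphi\rho'$ is
\begin{equation}\label{sym}
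\pm\frac\Gamma2\iint\big(\nabla\varphi(z)-\nabla\varphi(z')\big)\cdot K_0(z-z')\,\rho'(z)\rho'(z')\,dz\,dz'=O(\|\nabla^2\varphi\|_{L^\infty}),
\end{equation}
and the remaining part is at most $A\|\nabla\varphi\|_{L^\infty}$. We apply this with $\varphi$ a second derivative of the Green function, or of its regular part.

We now use the coordinate $\zeta=z-X$. We set $I=\int|\zeta|^2\rho$, $\phi=\frac1{2\pi}\log|\cdot|*\rho$ and
\[
\chi(t,\zeta)=\psi(t,X+\zeta)-\psi(t,X)-\nabla\psi(t,X)\cdot\zeta,\qquad\text{so that}\quad|\chi|+|\partial_t\chi|+|\zeta||\nabla\chi|\le A|\zeta|^2 .
\]
Then $\rho$ is transported by $\nabla^\perp(\gamma\phi+\chi)+\beta+v^>$, where $\beta(t)=\nabla^\perp\psi(X)-\dot X$. Since $\dot X=\int(\nabla^\perp\psi+v^>)\rho$, we have $|\beta|\le AI+\sigma^{10}$.

\smallskip\emph{Step 1: the moment of inertia.} We have
\[
\frac d{dt}\int\Big(\frac\gamma2\phi+\chi\Big)\rho=\int\big(\partial_t\chi+\nabla(\gamma\phi+\chi)\cdot(\beta+v^>)\big)\rho .
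\]
Since $\int\rho\nabla\phi=0$ and $|\nabla\phi|\lesssim1/\sigma$, the right hand side is at most $A(I+\sigma^9)$ in modulus. So the energy defect of $\rho$ satisfies $\sup_t\mathcal D\le A(\sigma^2+\sup_tI)$. By Lemma \ref{l_riesz} and the assumption on the support, $I\lesssim\sigma^2+\sigma^{1/2}\mathcal D$. As $A\sigma^{1/2}\ll1$, we conclude that $I\lesssim\sigma^2$.

\smallskip\emph{Step 2: the outer mass.} Let $h=|\zeta|\exp(2\pi\chi/\gamma)$. It is constant on the streamlines of a point vortex in the field $\nabla^\perp\chi$, that is
\[
\nabla h\cdot(\gamma K_0+\nabla^\perp\chi)=0 .
\]
For $|\zeta|\le\sigma^{1/4}$ we have $0.9|\zeta|\le h\le1.1|\zeta|$, $|\nabla h|+|\zeta||\nabla^2h|\lesssim1$ and $|\partial_th|\le A|\zeta|^3$.

For $\sigma^{1/3}\le s\le6^{12}\sigma^{1/3}$ let $m(s)=\sup_t\int_{|\zeta|>s}\rho\lesssim\sigma^2/s^2$. Split $\rho=\rho_{\rm in}+\rho_{\rm out}$ at the radius $s$. Taylor's formula and $\int\zeta\rho=0$ give
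\begin{equation}\label{inner}
|K_0*\rho_{\rm in}-K_0|\lesssim I/s^3\qquad\text{for }|\zeta|\ge3s .
\end{equation}
Let $\varphi$ be a smooth function of $h/s$ which equals $0$ for $h\le4s$ and $1$ for $h\ge5s$. Its gradient is supported in $\{3s\le|\zeta|\le6s\}$, and
\[
\frac d{dt}\int\varphi\rho=\int\Big(\partial_t\varphi+\nabla\varphi\cdot\big(\gamma(K_0*\rho_{\rm in}-K_0)+\gamma K_0*\rho_{\rm out}+\beta+v^>\big)\Big)\rho_{\rm out}.
\]
We symmetrize the term containing $K_0*\rho_{\rm out}$ as in \eqref{sym}, which bounds it by $Cs^{-2}m(s)^2$. Since $\int\varphi\rho=0$ initially, we obtain
\[
m(6s)\le A\Big(s^2+\frac{\sigma^2}{s^4}\Big)m(s)\le\sigma^{1/2}m(s).
\]
Twelve iterations give $m(s_1)\le\sigma^6$ for $s_1=6^{12}\sigma^{1/3}$.

\smallskip\emph{Step 3: the support.} Split $\rho$ at the radius $s_1$. Then $|K_0*\rho_{\rm out}|\lesssim(m(s_1)\sigma^{-2})^{1/2}\le\sigma^2$. Together with \eqref{inner}, this shows that $|\frac d{dt}h|\le A\sigma^{3/4}$ along any trajectory, as long as $3s_1\le|\zeta|\le\sigma^{1/4}$. So the support never leaves $\{|\zeta|\le5s_1\}$.
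\end{proof}

\subsection{The lanes}
Let $\langle\cdot\rangle$ denote the average in $y$, and set $\mathcal F_k(t,x)=\partial_x\langle|W_k|^2\rangle$.

\begin{lemma}\label{l_lane}
Every dipole of block $k$ satisfies $|q_j-\ii V_j|\le\lambda/2$, $|\dot z_j-\ii V_j|\le2\lambda$ and
\begin{equation}\label{lane}
\dot x_j(t)=-1+\Rea W_k(0,z_j(0))+\int_0^t\mathcal F_k(s,x_j(s))\,ds+O(V^{-1/3}).
\end{equation}
\end{lemma}

\begin{proof}
In $\dot X_j^\pm=\int v\rho_j^\pm$ the self-induced planar term vanishes. We may drop $v^>$ and replace all vortices of block $k$ by point vortices, at the cost of an error $O(V^{-10})$. The regular part $K-K_0$ of the field of dipole $j$ gives the same velocity $O(1/V)$ to its two vortices, because it is odd.

For $l\ne j$, let $W^l$ be the conjugate of the velocity of the $l$-th pair of point vortices. It is holomorphic near $z_j$, and it is $\tO(1/V)$ there with its derivatives. Writing $\mathcal W=W+\sum_{l\ne j}W^l$, we find
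\[
\dot z_j=q_j+\overline{W(z_j)}+\tO(V^{-1}),\qquad\dot d_j=\overline{\mathcal W'(z_j)\,d_j}+\tO(V^{-3}).
\]
The first equation gives the bound on $\dot z_j$. Since $d_j/\overline{d_j}=-q_j/\overline{q_j}$, the second gives $\dot q_j=\mathcal W'(z_j)\,q_j^2/\overline{q_j}+\tO(1/V)$. Write $q_j=\ii V_j+p$, where $|p|\le\lambda$. Then $q_j^2/\overline{q_j}=-\ii V_j-2p-\bar p+O(\lambda^2/V)$. Evaluating all functions at $z_j$, we get
\begin{align*}
\dot p&=-W'\,(\ii V_j+2p+\bar p)-\ii V_j\sum_{l\ne j}(W^l)'+\tO(1/V),\\
\frac d{dt}W&=\partial_tW+W'\,(\ii V_j+p+\overline W)+\tO(1/V).
\end{align*}
The large terms $\ii V_jW'$ cancel in the sum. The quantity $\mu=p+W(t,z_j)$ satisfies
\begin{equation}\label{mu}
\dot\mu=\partial_tW+W'\,(2\overline W+W-2\Rea\mu)-\ii V_j\sum_{l\ne j}(W^l)'+\tO(1/V),\qquad\dot x_j=\Rea\mu+\tO(1/V).
\end{equation}
In particular $\dot\mu=\tO(1)$.

We first average the sum in \eqref{mu}. The function $\wp=\partial_z\overline K$ is meromorphic and doubly periodic, and
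\[
V_j(W^l)'(z_j)=-V_j\Gamma d_l\,\wp'(z_j-z_l)+\tO(V^{-2})=c_{jl}\,\wp'(z_j-z_l)+\tO(1/V),
\]
with constants $|c_{jl}|\le1$. On the other hand $\frac d{dt}\wp(z_j-z_l)=\ii(V_j-V_l)\wp'(z_j-z_l)+\tO(1)$, and $|V_j-V_l|\ge V/n^3$. So the time integral of the sum is $\tO(1/V)$.

For the other terms, we cut the time into intervals of length $1/V_j$. In each of them $z_j$ runs once around a vertical circle at constant speed, up to an error $O(\lambda/V)$, and $\mu$ changes by $\tO(1/V)$. By Lemma \ref{l_low} we may replace these terms by their averages in $y$, with total error $\tO(V^{-1/2})$. Since $W$ is holomorphic and periodic, $\langle W'\rangle=\langle W'W\rangle=0$. Therefore
\[
\mu(t)=\mu(0)+\int_0^t\big\langle\partial_tW+2W'\overline W\big\rangle(s,x_j(s))\,ds+O(V^{-1/3}).
\]
By Lemma \ref{l_low}, $|\mu|\lesssim\lambda^{1/2}$, and so $|p|\le\lambda/2$. Finally, $\Rea\langle W\rangle$ is the mean of $v_1$ over $\T^2$, which is constant in time, and $2\Rea\langle W'\overline W\rangle=\mathcal F_k$. Taking real parts gives \eqref{lane}.
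\end{proof}

\subsection{Proof of Proposition \ref{p_motion}}
The function $\mathcal F_k$ is bounded and Lipschitz in $x$ on the strip containing the blocks $k,\dots,N$, uniformly in $k$. So \eqref{lane} gives (c) for small $T_0$, and then $|x_j|\le2T_0\le\delta/2$.

At the dipoles of a block $k'>k$ we have $W_{k'}-W_k=O(V_k^{-9/10})$ in $C^1$, on the whole vertical circle. Thus \eqref{lane}, with the index $k$ and the error $O(V_k^{-1/3})$, holds for all dipoles of the blocks $k'\ge k$. Let $j$ be in block $k$, let $l$ be in a block $k'\ge k$, and put $\Delta=x_j-x_l$. Then $|\Delta(0)|\ge w_k/n_k\ge V_k^{-1/3}$, and hence
\[
|\dot\Delta(t)|\lesssim|\Delta(0)|+\int_0^t|\Delta(s)|\,ds .
\]
This gives (d) for small $T_0$.

Finally, the vorticity of $v^{[0]}$ moves with speed at most $1/50$, so it stays well outside $\{|x|\le3\delta\}$. Together with Lemmas \ref{l_core} and \ref{l_lane}, this improves all the assumptions. Hence they hold on $[0,T_0]$, with $T_0$ independent of $N$ and $\lambda_1$. \qed

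\section{Crossing a stage}\label{s_stage}

In this section we prove Proposition \ref{p_stage}. We use the functions $F$, $\mathsf v$ and $D$ of Appendix \ref{a_pair}, which describe the flow past a single vortex pair. The index $j$ runs over the $n$ dipoles of the stage. In the strip $\{|x-x_S|\le10w\}$ we write
\[
v^N=U+\sum_jv_j .
\]
By \eqref{farblock}, $|U|\le1/50$ and $\|U\|_{C^2}\lesssim1$. Moreover $U=\overline W+O(V^{-9/10})$, so by Lemma \ref{l_low} the field $U$ varies by $O(\lambda w)$ over the window, along any curve of bounded speed. We denote by $z(t)$ the trajectory of $v^N$, and by $\hat z=\hat x+\ii\hat y$ the trajectory of $U$, issued from the same point at time $t_*$.

\subsection{Impact parameters}
We cut each horizontal line of the entrance strip into consecutive segments. The segment with left endpoint $\xi_*$ has length $c_*n^3/V$, where
\[
c_*=U_1(t_*,\xi_*)-\dot x_S(t_*)\in[0.9,1.1].
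\]
The leftover pieces have negligible measure. We fix one segment and parametrize it linearly by $h\in[0,1]$. By Proposition \ref{p_motion}, throughout the window
\begin{equation}\label{rel}
\frac d{dt}(\hat x-x_j)=c_*+O(\lambda w),\qquad\frac d{dt}(y_j-\hat y)=V_j+O(\lambda),
\end{equation}
where the ordinates are lifted to $\R$.

Let $t_j(h)$ be the unique time at which $\hat x=x_j$, and let $\phi_j(h)$ be the value of $y_j-\hat y$ at this time. The Jacobian of the flow of $U$ is $\Id+O(w)$, so implicit differentiation gives
\[
\phi_j'=-\kappa_j(1+O(\lambda w)),\qquad\kappa_j=n^3+j .
\]
Let $\{a\}\in[-\frac12,\frac12)$ denote $a$ modulo $1$, and define
\[
s_j(h)=\mathsf p\,\{\kappa_jh-\phi_j(0)\},\qquad\mathsf p=\frac{4\pi c_*}\Gamma,\qquad\text{so that}\quad c\lambda^8\le\frac n{\mathsf p}\le C\lambda^8 .
\]
By \eqref{rel}, for $|t-t_j|\le2/V$ we have
\[
\frac{\hat x-x_j}{r_j}=\mathsf p\,\big(y_j-\hat y+\kappa_jh-\phi_j(0)\big)+O(n^Cw).
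\]
The points $\hat z$ and $z_j$ are close on $\T^2$ only when $y_j-\hat y$ is close to an integer, and $\mathsf p\gg R$. We draw the following conclusions.
\begin{itemize}
\item If $|s_j|>2R$, then $|\hat z-z_j|\ge\frac32Rr$ throughout the window.
\item If $|s_j|\le2R$, there is a time interval $\mathcal T_j$, the \emph{encounter}, in which $\hat y-y_j$, taken modulo $1$, decreases from $2Rr$ to $-2Rr$, and
\begin{equation}\label{impact}
\frac{\hat x-x_j}{r_j}=s_j+O(n^Cw).
\end{equation}
Outside $\mathcal T_j$ we have $|\hat z-z_j|\ge\frac32Rr$.
\end{itemize}
The encounters are disjoint, because the lanes are at least $w/(2n)$ apart.

\begin{lemma}\label{l_stat}
Outside a set of $h\in[0,1]$ of measure $O(\lambda^{-2})$ we have
\begin{gather}
\min_j|s_j|\ge\lambda^{-10},\quad\#\{j:|s_j|\le2R\}\le\lambda^{10}R,\quad\sum_j|D'(s_j)|\le\lambda^{11},\quad\sum_{|s_j|>2R}|D'(s_j)|\le1,\label{stat1}\\
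\Big|\sum_jD'(s_j)\Big|\ge2\lambda^2.\label{stat2}
\end{gather}
\end{lemma}

\begin{proof}
Each $s_j$ is uniformly distributed in $[-\mathsf p/2,\mathsf p/2)$, and $|D'(s)|\lesssim\min(|s|^{-1},|s|^{-4})$. So \eqref{stat1} follows from Markov's inequality; for the third bound we apply it on the set where the first one holds.

Let $\mathcal N(h)=\#\{j:|s_j|\le\lambda^{-6}\}$. Its mean is comparable to $\lambda^2$. For $j\ne l$ we have $\gcd(\kappa_j,\kappa_l)\le n$. So the nonzero integer solutions of $a\kappa_j+a'\kappa_l=0$ are the multiples of one solution with $|a|,|a'|\ge n^2$. The $a$-th Fourier coefficient of the indicator function of an interval is at most $1/|a|$. Hence the events $\{|s_j|\le\lambda^{-6}\}$ and $\{|s_l|\le\lambda^{-6}\}$ have covariance $O(n^{-4})$. The variance of $\mathcal N$ is then $O(\lambda^2)$, and Chebyshev's inequality gives $|\{\mathcal N=0\}|\lesssim\lambda^{-2}$.

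The zeros of the functions $s_j$ cut $[0,1]$ into $O(n^4)$ intervals. On each of them the function $\Sigma_0=\sum_jD'(s_j)$ is increasing. Indeed $D''>0$, and when $s_j$ jumps from $\mathsf p/2$ to $-\mathsf p/2$ the value of $D'(s_j)$ jumps upwards. Where $\mathcal N\ge1$, Lemma \ref{l_pair}(a) gives $\Sigma_0'\gtrsim\mathsf p\,n^3\lambda^{12}$. Therefore
\[
\big|\{\mathcal N\ge1,\ |\Sigma_0|\le2\lambda^2\}\big|\lesssim\frac{n^4\lambda^2}{\mathsf p\,n^3\lambda^{12}}\lesssim\lambda^{-2},
\]
which proves \eqref{stat2}.
\end{proof}

\subsection{The trajectories}
Let $m_j=\Gamma r\,(r+|z-z_j|)^{-2}$. Then $\int_{\T^2}\sum_jm_j\lesssim\lambda^8r\log(1/r)$. By \eqref{far}, the integral of $\sum_j|\nabla v_j|\mathbf 1_{\{|z-z_j|\ge Rr\}}$ over $\T^2$ is $O(\lambda^8/R)$. The flow preserves area and the window has length $7w$. So, outside a set of starting points of measure $O(w\lambda^{-2})$,
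\begin{equation}\label{markov}
\int_{t_*}^{t_*+7w}\sum_jm_j\,dt\le\lambda^{11}r,\qquad\int_{t_*}^{t_*+7w}\sum_j|\nabla v_j|\,\mathbf 1_{\{|z-z_j|\ge Rr\}}\,dt\le\frac{\lambda^{10}}R
\end{equation}
along $z(t)$. From now on we assume \eqref{stat1}, \eqref{stat2} and \eqref{markov}.

Consider the maximal time interval on which $z(t)$ stays in the strip and at distance at least $r/2$ from all the $X_j^\pm$. On it $|v_j|\lesssim m_j$, so \eqref{markov} gives
\begin{equation}\label{close}
|z-\hat z|\le\lambda^{12}r .
\end{equation}
We need a much better estimate in the horizontal direction, and we obtain it from an approximate conservation law. Set
\[
\psi_j=\Gamma\big(G(z-z_j+r_j)-G(z-z_j-r_j)\big),\qquad v_j^\circ=\nabla^\perp\psi_j .
\]
By Proposition \ref{p_motion}(a) and (b), $|v_j-v_j^\circ|\lesssim\lambda m_j/V\lesssim\lambda$. Since $\nabla\psi_j\cdot v_j^\circ=0$, along the trajectory we have
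\[
\frac d{dt}\psi_j=\nabla\psi_j\cdot(v^N-\dot z_j)=V_j\Rea v_j^\circ+O\Big(\lambda m_j+\sum_{l\ne j}m_jm_l\Big).
\]
At each point all the $m_l$ but one are $\tO(1/V)$, so $\sum_j\sum_{l\ne j}m_jm_l\lesssim\sum_jm_j$. Hence $\tilde x=x-\sum_j\psi_j/V_j$ satisfies
\[
\frac d{dt}\tilde x=U_1(t,z)+O\Big(\frac\lambda V\sum_jm_j\Big).
\]
Initially $\tilde x-\hat x=\tO(V^{-2})$. By \eqref{markov} and \eqref{close} we conclude that
\begin{equation}\label{tilde}
|\tilde x-\hat x|\le\lambda^Cwr .
\end{equation}

During the encounter $\mathcal T_j$ let $\zeta=(z-z_j)/r_j$, with the nearest lift. Then $(\tilde x-x_j)/r_j=\Rea F(\zeta)+\tO(1/V)$. So \eqref{impact} and \eqref{tilde} give
\begin{equation}\label{level}
\Rea F(\zeta)=s_j+O(n^Cw).
\end{equation}
By \eqref{stat1} this does not vanish. The trajectory begins the encounter outside Kelvin's oval, so it never reaches the oval, and it stays at distance at least $0.7r$ from the vortices. Outside the encounters, \eqref{close} gives $|z-z_j|\ge Rr$ for all $j$. Thus the maximal interval is the whole window, and Proposition \ref{p_stage}(a) follows from \eqref{close}.

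\subsection{The Jacobian}
In the variable $\zeta$ and in the time $V_jt/r_j$, an encounter lasts at most $5R$. By \eqref{close}, it begins with $\Ima\zeta\ge\frac32R$ and ends with $\Ima\zeta\le-\frac32R$. By Proposition \ref{p_motion} and \eqref{farblock}, the velocity in these variables is $\mathsf v+\tO(1/V)$ in $C^1$ near the trajectory.

By \eqref{level} and Lemma \ref{l_pair}(b), the unperturbed trajectory with the same starting point satisfies $\exp\int|\nabla\mathsf v|\le\lambda^C$. Gronwall's inequality shows that the true trajectory and its Jacobian differ from the unperturbed ones by $\tO(1/V)$. So the Jacobian over any part of $\mathcal T_j$ is at most $\lambda^C$, and by Lemma \ref{l_pair} the Jacobian over the whole of $\mathcal T_j$ is
\[
\mathsf S(D'(s_j))+E_j,\qquad\|E_j\|\le\lambda^{12}R^{-2}.
\]
By \eqref{stat1}, $\sum_j\|E_j\|\le\lambda^{22}/R$. By \eqref{markov}, the integral of $|\nabla v^N|$ over the times outside the encounters is $O(\lambda^{10}/R)$.

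The shears commute, and by \eqref{stat1} all their partial products have norm at most $2\lambda^{11}$. Conjugating the errors by these partial products, we find
\[
\nabla\Phi^N_{t_*,t_*+7w}=\mathsf S(\Sigma)+O(\lambda^C/R),\qquad\Sigma=\sum_{|s_j|\le2R}D'(s_j).
\]
The same computation bounds the Jacobian between any two times by $\lambda^C$. Finally, $|\Sigma|\ge\lambda^2$ by \eqref{stat1} and \eqref{stat2}. Since $R=\lambda^b$, this proves Proposition \ref{p_stage}(b). \qed

\section{Final Comments}

The limit $v$ in Proposition \ref{p_main} is of some interest by itself. It is an energy conserving solution of the planar Euler equations, and a strong limit of smooth ones. Yet the limit $Y_{s,t}$ of the particle flows is not essentially injective, and the transport equation with field $v$ has solutions which lose their $L^2$ norm. Galeati \cite{Ga} proved that the transport equation is well behaved along the solution issued from a generic $L^2$ datum. The proof of Theorem \ref{t_baire} shows that the exceptional data are dense.

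There is no conflict with the theory of DiPerna and Lions \cite{DL}. Block $k$ has vorticity of total mass $2J\lambda_k^8$, so the vorticity of $v$ is not a finite measure near the front. That theory does apply away from the front, and for this reason all the energy is lost on a single moving plane.

We end with the limits of the result. The horizontal velocity is unbounded, and the exponent $s_0$ is very small. So we say nothing about the H\"older solutions of \cite{Is,BDSV,DT}, and we do not know whether the sequence in Theorem \ref{t_main} can be taken bounded in $L^\infty$, or its data bounded in a H\"older space. The energy which cascades is that of the third component, and we do not know whether smooth planar solutions can lose compactness. Finally, the limit datum cannot be smooth in our symmetry class, by weak-strong uniqueness. A cascade from a smooth limit datum would have to take place at or after a blow-up time.

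\appendix

\section{The flow past a vortex pair}\label{a_pair}

Two point vortices of circulations $4\pi$ and $-4\pi$, placed at $-1$ and $1$, move upwards with unit speed. In their frame the velocity is $\mathsf v=-\ii\overline{F'}$, where
\[
F(z)=z-2\log\frac{z+1}{z-1},\qquad F'(z)=\frac{z^2+3}{z^2-1}.
\]
The closed streamline through the stagnation points $\pm\ii\sqrt3$ is Kelvin's oval. It lies in $\{\Rea F=0\}$ and encloses the discs of radius $3/4$ about $\pm1$. The function $F$ maps its exterior conformally onto the complement of a segment of the imaginary axis.

\begin{lemma}\label{l_pair}
There is a smooth even function $D$ on $\R\setminus\{0\}$ such that the following holds, with absolute constants.
\begin{itemize}
\item[(a)] $D''>0$ and $D'(\pm\infty)=0$. Moreover $D''(s)$ is comparable to $s^{-2}$ for $|s|\le1$, and $D''(s)\lesssim|s|^{-5}$ for $|s|\ge1$.
\item[(b)] Along a trajectory of $\mathsf v$ outside the oval, with $\Rea F=s\ne0$, we have $\int|\nabla\mathsf v|\,dt\lesssim\log(2+1/|s|)$. For $R\ge10$, the Jacobian of the flow from a point with $y\ge R$ to a point with $y\le-R$ is
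\[
\mathsf S(D'(s))+O\big((1+|D'(s)|)R^{-2}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be the inverse of $F$, and write $F=s+\ii\tau$. Along a trajectory $s$ is constant and $\dot\tau=-|Z'|^{-2}$. At infinity, $Z'=1+O(|F|^{-2})$ and $Z''=O(|F|^{-3})$. At the two ends of the slit $Z$ has square root singularities, and elsewhere it is smooth up to each side of the slit. Define
\[
D(s)=\int_\R\big(|Z'(s+\ii\tau)|^2-1\big)\,d\tau .
\]
Since $\Delta|Z'|^2=4|Z''|^2$ and the $\tau$ derivatives integrate to zero,
\[
D''(s)=4\int_\R|Z''(s+\ii\tau)|^2\,d\tau .
\]
Near an end $F_0$ of the slit, $|Z''|^2$ is comparable to $|F-F_0|^{-3}$. This gives (a).

Outside the oval $|\nabla\mathsf v|\lesssim(1+|z|)^{-3}$. Also $dt=|Z'|^2|d\tau|$, and $|Z'|^2\lesssim|F-F_0|^{-1}$ near $F_0$. This gives the first claim in (b).

For the second, let $\vartheta=\tau-\int_\tau^\infty(|Z'(s+\ii\tau')|^2-1)\,d\tau'$. Then $\dot\vartheta=-1$, so the flow is a translation in the coordinates $(s,\vartheta)$. The Jacobian of $(s,\vartheta)$ with respect to $(x,y)$ is $\Id+O(R^{-2})$ for $y\ge R$. The same is true of $(s,\vartheta+D(s))$ for $y\le-R$.
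\end{proof}

\section{Almost maximizers of the logarithmic energy}

For compactly supported bounded densities on $\R^2$, let $\mathcal E(\rho,\rho')=-\iint\log|z-z'|\,\rho(z)\rho'(z')\,dz\,dz'$.

\begin{lemma}\label{l_riesz}
Let $\rho\le1/(\pi\sigma^2)$ be a compactly supported probability density, and define its \emph{energy defect} by
\[
\mathcal D=\log\frac1\sigma+\frac14-\mathcal E(\rho,\rho).
\]
Then $\mathcal D\ge0$, with equality for the uniform density on a disc of radius $\sigma$. Moreover there is a disc of radius $2e^5\sigma$ outside which $\rho$ has mass at most $\mathcal D$.
\end{lemma}

\begin{proof}
By scaling we may take $\sigma=1$. By the Riesz rearrangement inequality and the bathtub principle, a density bounded by $1/\pi$ with mass $m\le1$ has energy at most that of the uniform disc, namely $m^2(\frac14-\frac12\log m)\le\frac14$. Also $\int\log_+\frac1{|z-z'|}\rho(z')\,dz'\le\frac12$ for all $z$.

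Let $B=\{z:\int\log|z-z'|\,\rho(z')\,dz'<2\}$. Put $\rho_1=\rho\mathbf 1_B$ and $\rho_2=\rho-\rho_1$, and let $m_2$ be the mass of $\rho_2$. Then
\[
\mathcal E(\rho,\rho)=\mathcal E(\rho_1,\rho_1)+\mathcal E(\rho_1,\rho_2)+\mathcal E(\rho,\rho_2)\le\frac14+\frac{m_2}2-2m_2 ,
\]
so $m_2\le\mathcal D$. For $z_1,z_2\in B$ we integrate the inequality
\[
\log|z_1-z'|+\log|z_2-z'|\ge\log\frac{|z_1-z_2|}2-\log_+\frac1{|z_1-z'|}-\log_+\frac1{|z_2-z'|}
\]
against $\rho(z')$. This gives $|z_1-z_2|\le2e^5$.
\end{proof}

\end{document}
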